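\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dec}{Dec}

\begin{document}

\title[Decoupling for convex domains]{Decoupling for arbitrary convex domains and embeddings of decomposition spaces}
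\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An open convex subset of $\R^d$ without lines has a canonical Whitney covering, and hence a scale of decomposition spaces. For such spaces and $2<p<\infty$, the general embedding theory leaves a gap: its sufficient condition involves the exponent $p'$, and its necessary condition the exponent $2$. We show that $2$ is the correct exponent, up to an arbitrarily small power loss, whenever $p\le 2(d+1)/(d-1)$.

This follows from our main theorem. The $\ell^2$ decoupling inequality of Bourgain and Demeter holds, in its full range of exponents, for \emph{every} convex hypersurface in every dimension. No smoothness or curvature is assumed, and the constant does not depend on the hypersurface. The proof is an induction on the dimension and uses no multilinear Kakeya or restriction estimate. As a further application, we obtain the discrete restriction estimate for arbitrary sets of lattice points in convex position.
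\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove a decoupling theorem that assumes only convexity, and to deduce embedding theorems for decomposition spaces from it. We first describe the problem and the earlier work. We then fix notation, state the results, and outline the paper.

\subsection{Motivation and related work}

Decomposition spaces go back to Feichtinger and Gr\"obner \cite{FG}. Given a covering $\cQ=(Q_i)_{i\in I}$ of an open set of frequencies, a subordinate partition of unity $(\varphi_i)$ and a weight $w$, the norm of $f$ in $\cD(\cQ,L^p,\ell^q_w)$ is the $\ell^q$ norm of $(w_i\|f_i\|_p)_{i\in I}$, where $f_i=\cF^{-1}(\varphi_i\widehat f\,)$. Voigtlaender \cite{V} developed general criteria for embeddings between two such spaces.

Suppose that $\cQ$ is finer than a second covering $\cP$, and that both spaces use the same $p\in(2,\infty)$. One then has to estimate $\|\sum f_i\|_p$, where the sum runs over the sets $Q_i$ that meet a given set of $\cP$. Interpolation gives a bound by the $\ell^{p'}$ norm of $(\|f_i\|_p)$. Random signs show that no exponent larger than $2$ can replace $p'$. These two facts lead to the sufficient and the necessary condition in \cite[Theorem 7.4]{V}. Roughly speaking, the sufficient condition is sharp if the small sets have comparable measures and weights within each large set. In the other cases the gap is left open in \cite{V}. It arises naturally when $\cQ$ covers a proper subdomain by sets that shrink towards the boundary.

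Every convex domain has a canonical covering of this kind, by Macbeath regions (see \cite{BL}). For a half-line it is the dyadic covering, and for an orthant it gives spaces of dominating mixed smoothness. For a symmetric cone it gives the Besov spaces of B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR}, who related the case of light cones to Wolff's inequality \cite{Wo}. For a ball, the $\ell^2$ estimate in question is the decoupling theorem of Bourgain and Demeter \cite{BD}. That theorem applies to $C^2$ hypersurfaces with positive definite second fundamental form.

There has been much work on removing these hypotheses. For smooth surfaces in $\R^3$ and certain degenerate smooth hypersurfaces, see Guth, Maldague and Oh \cite{GMO}, Li and Yang \cite{LY}, and the references there. The result closest to ours is due to Roy \cite{Roy}, who proved a uniform decoupling inequality for all convex curves in the plane. For finite subsets of convex curves, see also Cushman, Demeter and Wu \cite{CDW}. To our knowledge, the case of general convex hypersurfaces was open in every dimension $d\ge3$. A basic difficulty is that their caps can have very different shapes and orientations, so that there is no common parabolic scaling.

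\subsection{Notation}

A \textbf{convex domain} is a nonempty open convex set containing no line. A \textbf{body} is a compact convex set $B=-B$ with nonempty interior. We write $|x|_B$ for its gauge, $B^\circ$ for its polar, and $|B|$ for its measure. The Euclidean unit ball is $\BB$. Two bodies are \textbf{comparable} if each lies in a constant multiple of the other. By John's theorem, each body is comparable to an ellipsoid. In particular,
\begin{equation}\label{eq:vol}
B\subset B'\quad\Longrightarrow\quad B'\subset C\,(|B'|/|B|)\,B .
\end{equation}

The \textbf{spectrum} of a function is the support of its Fourier transform. We put
\[
p_d=\frac{2(d+1)}{d-1}\in(2,\infty],\qquad
\phi_{B,N}(x)=|B|^{-1}(1+|x|_B)^{-N},\qquad \phi_B=\phi_{B,d+1}.
\]
If $\widehat k$ is a smooth bump function adapted to a translate of $CB^\circ$, then $|k|\lesssim_N\phi_{B,N}$. Hence a bounded function $g$ with spectrum in such a translate satisfies
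\begin{equation}\label{eq:const}
|g|^r\lesssim_{N,r}|g|^r*\phi_{B,N}\qquad(1\le r<\infty).
\end{equation}
Finally,
\begin{equation}\label{eq:peetre}
\phi_B(x-y)\le(1+|y|_B)^{d+1}\phi_B(x),\qquad\text{and thus}\qquad
\phi_{B,2d+2}*\phi_{B'}\lesssim\phi_{B'}\ \text{ if }B\subset CB'.
\end{equation}

\subsection{Overview of new results}

For a convex domain $K$ and $\xi,\zeta\in K$, let
\[
\delta_K(\xi,\zeta)=\log\min\bigl\{\lambda\ge1:\ \Kb-\zeta\subset\lambda(\Kb-\xi),\ \ \Kb-\xi\subset\lambda(\Kb-\zeta)\bigr\}.
\]
This is the part metric of \cite{BB}; it is equivalent to the Hilbert metric. Its unit ball about $\xi$ is essentially the \textbf{Macbeath region} $\xi+\frac12M_K(\xi)$, where
\[
M_K(\xi)=(\Kb-\xi)\cap(\xi-\Kb).
\]
A family $(\Gamma_i)_{i\in I}$ of nonempty compact subsets of $K$ is a \textbf{Whitney family} with constant $A\ge1$ if each $\Gamma_i$ has $\delta_K$-diameter at most $A$, and each ball of radius $1$ meets at most $A$ of these sets. It has \textbf{size} $R\ge2$ if its union has diameter at most $\log R$.

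\begin{thm}\label{thm:main}
Let $d\ge1$, $2\le p\le p_d$, $A\ge1$ and $\eps>0$. There is a constant $C=C(d,p,A,\eps)$ with the following property. Let $K\subset\R^d$ be any convex domain, and let $(\Gamma_i)$ be a Whitney family in $K$ with constant $A$ and size $R$. If $f_i\in L^p(\R^d)$ has spectrum in $\Gamma_i$, then
\[
\Bigl\|\sum_if_i\Bigr\|_p\le C\,R^\eps\Bigl(\sum_i\|f_i\|_p^2\Bigr)^{1/2}.
\]
If $K$ is a cone and $d\ge2$, the same holds for $2\le p\le p_{d-1}$.
\end{thm}

To relate this to the usual formulation, let $\Omega$ be a convex domain with $\BB\subset\overline\Omega\subset d\BB$, and let $0<t<1$. The $t$-neighborhood of $\partial\Omega$ has diameter at most $\log(C/t)$ in $K=(1+2t)\Omega$. So it decouples into Macbeath regions with constant $C_\eps t^{-\eps}$, uniformly in $\Omega$. If $\partial\Omega$ is smooth and positively curved, these regions are the familiar boxes of dimensions $t^{1/2}\times\dots\times t^{1/2}\times t$. Thus Theorem~\ref{thm:main} contains the theorem of \cite{BD}. The ball and the light cone show that the two ranges of $p$ cannot be enlarged.

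We now state the embedding theorem, using the terminology of \cite{V}. Let $\cQ=(Q_i)_{i\in I}$ be an almost structured covering of a convex domain $K\subset\R^d$, $d\ge2$, such that $(\overline{Q_i})$ is a Whitney family. Let $\cP=(P_j)_{j\in J}$ be an almost structured covering to which $\cQ$ is almost subordinate. Let $w$ and $\widetilde w$ be moderate weights for $\cQ$ and $\cP$. Choose points $\xi_i\in Q_i$ and arbitrary base points $o_j\in K$, and put
\[
I_j=\{i\in I:Q_i\cap P_j\neq\emptyset\},\qquad R_{ij}=\exp\delta_K(o_j,\xi_i).
\]
Set $p_*=p_d$. If $K$ is a cone and $d\ge3$, one may take $p_*=p_{d-1}$ instead.

\begin{thm}\label{thm:emb}
Let $0<q_1,q_2\le\infty$ and $1/t=(1/q_2-1/q_1)_+$.
\begin{enumerate}
\item Let $2\le p\le p_*$ and $1/r=(1/2-1/q_1)_+$. If
\[
\Bigl\|\Bigl(\widetilde w_j\,\bigl\|(R_{ij}^{\,\eps}/w_i)_{i\in I_j}\bigr\|_{\ell^r}\Bigr)_{j\in J}\Bigr\|_{\ell^t}<\infty
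\]
for some $\eps>0$, then $\cD(\cQ,L^p,\ell^{q_1}_w)\hookrightarrow\cD(\cP,L^p,\ell^{q_2}_{\widetilde w})$.
\item Let $p_*'\le p\le2$ and $1/r=(1/q_2-1/2)_+$. If
\[
\Bigl\|\Bigl(\widetilde w_j^{-1}\,\bigl\|(R_{ij}^{\,\eps}\,w_i)_{i\in I_j}\bigr\|_{\ell^r}\Bigr)_{j\in J}\Bigr\|_{\ell^t}<\infty
\]
for some $\eps>0$, then $\cD(\cP,L^p,\ell^{q_1}_{\widetilde w})\hookrightarrow\cD(\cQ,L^p,\ell^{q_2}_w)$.
\end{enumerate}
\end{thm}

As in \cite{V}, the first map is $\widehat f\mapsto\sum_i\varphi_i\widehat f$, and the second restricts $\widehat f$ to $K$. In both cases the same condition with $\eps=0$ is necessary, by \cite[Theorems 7.4(3) and 7.2(3)]{V}. So the gap is closed, up to the factor $R_{ij}^{\,\eps}$, for all convex domains and all moderate weights.

Theorem~\ref{thm:main} also has an arithmetic consequence. A finite set is in \textbf{convex position} if each of its points is a vertex of its convex hull.

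\begin{cor}\label{cor:lattice}
Let $d\ge2$, and let $\Xi\subset\Z^d\cap[-N,N]^d$ be in convex position. Then
\[
\Bigl\|\sum_{\xi\in\Xi}a_\xi e^{2\pi i\langle x,\xi\rangle}\Bigr\|_{L^{p_d}([0,1]^d)}
\le C(d,\eps)\,N^\eps\Bigl(\sum_{\xi\in\Xi}|a_\xi|^2\Bigr)^{1/2}.
\]
\end{cor}

For $d=3$, this shows that $\Xi$ has $O(N^\eps(\#\Xi)^2)$ additive quadruples. Taking $a_\xi=1$ recovers, up to $N^\eps$, Andrews' bound $\#\Xi\lesssim N^{d(d-1)/(d+1)}$ from \cite{An}.

\subsection{Structure of the paper}

Section~\ref{sec:whitney} contains the geometry of Whitney families, and Section~\ref{sec:aux} adapts two known decoupling techniques to them. The proof of Theorem~\ref{thm:main} is by contradiction. In Section~\ref{sec:extremal} we consider a set on which a nearly extremal sum is large. Decoupling in lower dimensions forces this set to be sparse along subspaces. In Section~\ref{sec:proof} we combine these estimates for $d$ different caps, and conclude that the set is sparse in the intersection of the duals of all caps. Plancherel's theorem then shows that there are too few caps to produce the assumed failure of decoupling. Section~\ref{sec:appl} gives the applications.

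\section{Whitney families and their intermediate scales}\label{sec:whitney}

We first collect the facts about convex domains that replace curvature and rescaling. All constants are independent of the domain.

\subsection{The geometry of Macbeath regions}

\begin{lem}\label{lem:metric}
Let $K$ be a convex domain, $\delta=\delta_K$, $M=M_K$ and $\xi\in K$.
\begin{enumerate}
\item For $\zeta\in K$ and $t>0$, we have $\delta(\xi,\zeta)\le\log(1+t)$ if and only if $\xi+(\xi-\zeta)/t$ and $\zeta+(\zeta-\xi)/t$ lie in $\Kb$. The function $\delta$ is a metric. Its restriction to an affine section $K\cap H$ is $\delta_{K\cap H}$.
\item If $\delta(\xi,\zeta)\le r$, then $M(\zeta)\subset e^rM(\xi)$ and $\zeta-\xi\in(e^r-1)M(\xi)$. If $\zeta-\xi\in tM(\xi)$ with $t<1$, then $\zeta\in K$ and $\delta(\xi,\zeta)\le-\log(1-t)$.
\item A $c$-separated subset of a ball of radius $r$ has at most $C(d,c)e^{2dr}$ elements.
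\end{enumerate}
\end{lem}

\begin{proof}
Ad (1): Put $Z=\Kb-\xi$ and $a=\xi-\zeta$, so that $\Kb-\zeta=Z+a$. If $a/t\in Z$, then $Z+a\subset(1+t)Z$. Conversely, this inclusion says that the contraction $x\mapsto(x+a)/(1+t)$ preserves $Z$, so its fixed point $a/t$ lies in $Z$. This gives the equivalence and the statement on sections. The triangle inequality follows from the definition. Two distinct points at distance $0$ would span a line in $K$.

Ad (2): The first inclusion follows from the definition, and the other claims follow from (1).

Ad (3): Let $\xi$ be the center of the ball. For small $c'=c'(c)$, the sets $\zeta+c'M(\zeta)$ associated with the separated points are disjoint. Each contains a translate of $c'e^{-r}M(\xi)$ and lies in $\xi+2e^rM(\xi)$. Compare volumes.
\end{proof}

On a curved surface, a normal vector determines the point at which it occurs. The next lemma is our substitute for this fact.

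\begin{lem}\label{lem:shape}
Let $B$ be a body and $\Lambda\ge2$. A $1$-separated set of points $\xi\in K$ with $B\subset M_K(\xi)\subset\Lambda B$ has at most $\Lambda^{C(d)}$ elements.
\end{lem}

\begin{proof}
The John ellipsoids of these bodies fall into $\Lambda^{C}$ classes, each consisting of mutually comparable ellipsoids. It suffices to bound the cardinality of one class by a constant. After a linear change of variables, $\BB\subset M_K(\xi)\subset C_1\BB$ throughout the class. By Lemma~\ref{lem:metric}(2), the points have Euclidean distances at least $1/2$. Passing to a fixed proportion of them, we may assume that these distances are at least $r=4C_1$.

Order the points, and partition the unit sphere into $O(1)$ sets of diameter at most $1/r$. Color each pair by the set containing the direction from the earlier to the later point. If there are sufficiently many points, Ramsey's theorem gives a monochromatic triple. The unit vectors $y,y'$ pointing from its middle point $\xi$ to the other two satisfy $|y+y'|\le1/r$. The convex set $\Kb-\xi$ therefore contains $ry$, $ry'$ and $-r(y+y')$. It thus contains $\pm\frac r2y$, which contradicts $M_K(\xi)\subset C_1\BB$.
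\end{proof}

\subsection{The decoupling exponent}

In a Whitney family we mark points $\xi_i\in\Gamma_i$ and put $M_i=M_K(\xi_i)$ and $T_i=M_i^\circ$. The $1$-neighborhoods of the $\Gamma_i$ again form a Whitney family. By Lemma~\ref{lem:metric}(2), we can choose Fourier multipliers $\Pi_i$ whose symbols equal $1$ near $\Gamma_i$, vanish outside the $1$-neighborhood of $\Gamma_i$, and have kernels bounded by $C_N\phi_{T_i,N}$.

For $0\le\sigma\le1$ and $2/p=1-\sigma$, let $\Dec_{A,\sigma}(R)$ be the least constant such that
\[
\Bigl\|\sum_if_i\Bigr\|_p^2\le\Dec_{A,\sigma}(R)\sum_i\|f_i\|_p^2
\]
for all convex domains in $\R^d$, all Whitney families with constant $A$ and size $R$, and all $f_i\in L^p$ with spectrum in $\Gamma_i$. Define
\[
\eta(\sigma)=\limsup_{R\to\infty}\frac{\log\Dec_{A,\sigma}(R)}{\log R}.
\]

\begin{lem}\label{lem:eta}
The function $\eta$ does not depend on $A$. It is finite, nonnegative and convex, and $\eta(0)=0$.
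\end{lem}

\begin{proof}
Using multipliers whose kernels have bounded $L^1$ norms, split each $f_i$ into $O(1)$ functions with spectra of diameter at most $1$. By Lemma~\ref{lem:metric}(3), these spectra can be colored with $O(1)$ colors so that distinct sets of one color have distance greater than $2$. Thus $\Dec_{1,\sigma}\le\Dec_{A,\sigma}\lesssim\Dec_{1,\sigma}$. Finiteness also follows from Lemma~\ref{lem:metric}(3), and $\eta(0)=0$ follows from Plancherel's theorem. For convexity, interpolate the operator $(h_i)\mapsto\sum\Pi_ih_i$ from $\ell^2(L^p)$ to $L^p$.
\end{proof}

\subsection{Intermediate scales}

Fix a Whitney family of size $R$ with union $\Gamma$. We obtain coarser families by enlarging the domain. For a \textbf{level} $u\in[0,1]$, put
\[
E=\conv(\Gamma-\Gamma),\qquad K_u=K+R^{-u}E,\qquad\delta_u=\delta_{K_u},\qquad
M_i^u=M_{K_u}(\xi_i),\qquad T_i^u=(M_i^u)^\circ .
\]

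\begin{lem}\label{lem:scales}
For $u\le v$, the following hold on $\Gamma$:
\begin{gather*}
M_K\subset M_{K_v}\subset M_{K_u}\subset R^{v-u}M_{K_v},\qquad
\delta_u\le\delta_v\le\delta_u+(v-u)\log R,\\
\delta_0\le\log2,\qquad\delta_1\le\delta_K\le\delta_1+\log2 .
\end{gather*}
In particular, $T_i^u\subset T_i^v\subset R^{v-u}T_i^u$ and $T_i^v\subset T_i$.
\end{lem}

\begin{proof}
Let $\xi,\zeta\in\Gamma$. Since $\overline{K_u}-\xi=(\Kb-\xi)+R^{-u}E$, and both summands are convex sets containing $0$, we have
\[
\Kb-\xi\subset\overline{K_v}-\xi\subset\overline{K_u}-\xi\subset R^{v-u}(\overline{K_v}-\xi).
\]
Also $E\subset R(\Kb-\xi)$, because $\Gamma-\zeta\subset\Kb-\zeta\subset R(\Kb-\xi)$. Hence $\overline{K_1}-\xi\subset2(\Kb-\xi)$. Next, $\overline{K_0}-\zeta\subset(\overline{K_0}-\xi)+E\subset2(\overline{K_0}-\xi)$. Finally, adding a multiple of $E$ to a domain preserves the inclusions that define the metric, so it does not increase distances. All claims follow.
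\end{proof}

For $S\subset I$, write $f_S=\sum_{i\in S}f_i$ and $\Gamma_S=\bigcup_{i\in S}\Gamma_i$. We call $S$ a \textbf{$u$-cluster} if its marked points have $\delta_u$-diameter at most $2$. The bodies $T_i^u$, $i\in S$, are then comparable. The whole index set is a $0$-cluster, and a $1$-cluster has $O(1)$ elements.

A \textbf{$v$-partition} of $S$ is a partition into sets $\tau$, each with a center $i(\tau)\in\tau$, with two properties: the points $\xi_{i(\tau)}$ are $1$-separated for $\delta_v$, and $\delta_v(\xi_i,\xi_{i(\tau)})\le1$ for $i\in\tau$. Such a partition is obtained from any maximal $1$-separated subset. Its members are $v$-clusters, and we write $M_\tau=M^v_{i(\tau)}$ and $T_\tau=T^v_{i(\tau)}$. If $S$ is a $u$-cluster and $u\le v$, then Lemmas~\ref{lem:metric} and~\ref{lem:scales} give:
\begin{itemize}
\item $(\Gamma_\tau)_\tau$ is a Whitney family in $K_v$, with bounded constant and size $CR^{v-u}$;
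\item $(\Gamma_i)_{i\in S}$ has size $CR^{1-u}$ in $K$.
\end{itemize}

\section{Two auxiliary estimates}\label{sec:aux}

Both results of this section are obtained by passing through many closely spaced levels. The first shows that decoupling implies a weighted version of itself. For the paraboloid, this is the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}; see also \cite{CIW} for weighted formulations.

\begin{prop}\label{prop:weighted}
Let $0<\sigma<1$, $2/p=1-\sigma$ and $\eps>0$. For a Whitney family of size $R$, functions $h_i\in L^p$ and $0\le\rho\in L^1$, we have
\[
\int\Bigl|\sum_i\Pi_ih_i\Bigr|^2\rho^\sigma\lesssim R^{\eta(\sigma)+\eps}\sum_i\int|h_i|^2\,(\rho*\phi_{T_i})^\sigma .
\]
\end{prop}

\begin{proof}
We use the clusters of the Whitney family of $1$-neighborhoods, which carries the spectra of the functions $g_i=\Pi_ih_i$. For a probability measure $\kappa$, put
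\[
\cE(g,\kappa)=\int(|g|^p*\kappa)^{1-\sigma}(\rho*\kappa)^\sigma .
\]
H\"older's inequality gives $\cE(g,\kappa)\le\cE(g,\kappa*\kappa')$ for every probability measure $\kappa'$.

Fix a large integer $n$. Let $S$ be a $u$-cluster, $i\in S$ and $v=u+1/n$, and take a $v$-partition of $S$. Let $\psi$ be a linear rescaling of a fixed Schwartz function, with $\|\psi\|_p=1$, whose Fourier transform is adapted to and supported in $cR^{-1/n}M_i^u$. For small $c$, multiplication by $\psi(x-\cdot)$ enlarges the spectrum of each $g_\tau$ by at most $1$ in the metric $\delta_v$. We apply the definition of $\eta=\eta(\sigma)$ to these products, average in $x$, and use Minkowski's inequality. With $\kappa'=\kappa*|\psi|^p$, this gives pointwise
\[
(|g_S|^p*\kappa')^{2/p}\lesssim R^{(\eta+1/n)/n}\sum_\tau(|g_\tau|^p*\kappa')^{2/p}.
\]
Hence $\cE(g_S,\kappa)\lesssim R^{(\eta+1/n)/n}\sum_\tau\cE(g_\tau,\kappa')$. Start with $S=I$ and the Dirac mass, and iterate $n$ times. Since $1$-clusters have $O(1)$ elements, we get
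\[
\int|g_I|^2\rho^\sigma\lesssim R^{\eta+1/n}\sum_i\cE(g_i,\kappa_i).
\]
Here each moment of $\kappa_i$ with respect to the gauge of $B=R^{1/n}T_i$ is bounded independently of $R$.

Put $H=|h_i|^2*\phi_B$. Then $|g_i|^2\lesssim R^{d/n}H$. By \eqref{eq:peetre}, it follows that $(|g_i|^p*\kappa_i)^{2/p}\lesssim R^{d/n}H$, and also that $\kappa_i*\phi_B\lesssim\phi_B\le R^{1/n}\phi_{T_i}$. Fubini's theorem and Jensen's inequality now give
\[
\cE(g_i,\kappa_i)\lesssim R^{d/n}\int|h_i|^2(\rho*\kappa_i*\phi_B)^\sigma
\lesssim R^{(d+1)/n}\int|h_i|^2(\rho*\phi_{T_i})^\sigma .\qedhere
\]
\end{proof}

The second result treats a family whose members all extend across a common slab of codimension $k$. Such a family decouples as in dimension $d-k$. The proof adapts the iteration of Pramanik and Seeger \cite{PS}.

\begin{prop}\label{prop:slab}
Let $1\le k<d$ and $q=p_{d-k}$. Assume the first assertion of Theorem~\ref{thm:main} in dimension $d-k$. Let $\pi:\R^d\to\R^k$ be linear and $\Lambda\ge1$. Consider a Whitney family of size $R$ such that $\BB\subset\pi M_i$ for all $i$, and such that $\pi\Gamma$ has Euclidean diameter at most $\Lambda$. If $f_i\in L^q$ has spectrum in $\Gamma_i$, then
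\[
\Bigl\|\sum_if_i\Bigr\|_q^2\lesssim_\eps\Lambda^{2k}R^\eps\sum_i\|f_i\|_q^2 .
\]
\end{prop}

\begin{proof}
Fix a large integer $n$ and a small $c>0$. Use a smooth partition of unity in the variable $\pi\xi$ and the triangle inequality. At the cost of a factor $C(\Lambda R^{1/n})^{2k}$, we may assume that all spectra lie in $\{\xi:|\pi\xi-y|\le cR^{-1/n}\}$ for one $y\in\R^k$.

Let $S$ be a $u$-cluster, $i\in S$ and $v=u+1/n$, and take a $v$-partition of $S$. Choose a linear right inverse $L$ of $\pi$ that maps the standard basis into $M_i$. For $\zeta\in\Gamma_S$,
\[
L\BB\subset CM_i^u\subset C'R^{1/n}M_{K_v}(\zeta).
\]
So the projection $\zeta\mapsto\zeta-L(\pi\zeta-y)$ onto $H=\pi^{-1}(y)$ moves each point of the spectra by at most $1$ in the metric $\delta_v$, provided $c$ is small. By Lemma~\ref{lem:metric}(1), the projected spectra of the nonzero $f_\tau$ form a Whitney family in $K_v\cap H$, with bounded constant and size $CR^{1/n}$.

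Restrict the $f_\tau$ to a plane parallel to $(L\R^k)^\perp$. The restrictions have their spectra in the projected sets, if $H$ is identified with $\R^d/L\R^k$. Apply the theorem in dimension $d-k$ on each such plane, and then Minkowski's inequality. This yields $\|f_S\|_q^2\lesssim R^{1/n^2}\sum_\tau\|f_\tau\|_q^2$. After $n$ iterations, the total loss is $C\Lambda^{2k}R^{(2k+1)/n}$.
\end{proof}

\section{Properties of extremal families}\label{sec:extremal}

For $d=1$, a Whitney family of size $R$ has $O(\log R)$ members, so Theorem~\ref{thm:main} follows from the Cauchy--Schwarz inequality. Let $d\ge2$, and assume that the first assertion of the theorem holds in all lower dimensions but fails in dimension $d$. In this section we describe the structure of a counterexample.

\subsection{Choice of a counterexample}

By Lemma~\ref{lem:eta}, there is $\sigma\in(0,\frac2{d+1})$ at which $\eta$ is positive and differentiable. Fix it, and put
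\[
\frac2p=1-\sigma,\qquad\eta=\eta(\sigma),\qquad D=\eta'(\sigma),\qquad
\Delta=\sigma D-\eta,\qquad G=D-\Delta=\eta+\frac{2D}p .
\]
By convexity, $0\le\Delta<\sigma D$. Hence $D,G>0$ and
\begin{equation}\label{eq:beta}
\beta:=D-\frac{d+1}2\,\Delta=G-\frac{d-1}2\,\Delta>0 .
\end{equation}
Our goal is to contradict \eqref{eq:beta}. Informally, $G$ measures how much the pieces reinforce each other, and $D$ measures how much more spread out they are than their sum.

From now on, domains, index sets, functions and bodies depend on a parameter $R$ that tends to infinity along a sequence. Levels and real exponents are fixed. We pass to subsequences without comment. The notation $a\lessapprox b$ means $a\le R^{o(1)}b$, uniformly in any further variables. If a statement involving $R^\eps$ holds for each fixed $\eps>0$ and all large $R$, then it also holds for some $\eps=o(1)$.

\begin{lem}\label{lem:start}
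There are Whitney families $(\Gamma_i)_{i\in I}$ with bounded constant and size $R\to\infty$, nonzero functions $f_i$ with spectrum in $\Gamma_i$, and measurable sets $X$, such that
\[
|X|=1,\qquad\sum_i\|f_i\|_p^2=R^{-\eta},\qquad|f_I|\gtrapprox1\ \text{ on }X.
\]
\end{lem}

\begin{proof}
By the definition of $\eta$, there are families with $\|f_I\|_p^2\gtrapprox R^\eta\sum\|f_i\|_p^2>0$. Fix $i_0$ and put $Z=RT_{i_0}$. Choose $\psi$ with spectrum in $\frac1{2R}M_{i_0}$, with $|\psi|\ge1$ on $Z$, and with $\|\psi\|_p^p\lesssim|Z|$. By Fubini's theorem and Minkowski's inequality,
\[
\int\|f_I\|_{L^p(x+Z)}^p\,dx=|Z|\,\|f_I\|_p^p,\qquad
\int\Bigl(\sum_i\|\psi(\cdot-x)f_i\|_p^2\Bigr)^{p/2}dx\lesssim|Z|\Bigl(\sum_i\|f_i\|_p^2\Bigr)^{p/2}.
\]
So we may multiply by a suitable translate of $\psi$, pass to $1$-neighborhoods, and translate, to achieve
\[
\|f_I\|_{L^p(Z)}^2\gtrapprox R^\eta\sum_i\|f_i\|_p^2\gtrapprox\|f_I\|_p^2>0.
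\]
Bernstein's inequality gives $\|f_I\|_\infty\le R^C|Z|^{-1/p}\|f_I\|_p$. Thus $O(\log R)$ dyadic level sets carry at least half of $\int_Z|f_I|^p$. Let $X$ be the one with the largest contribution. A dilation and multiplication by a constant give the stated normalization.
\end{proof}

We fix these data, and define the \textbf{amplitude} $\alpha_u(S)$ of a set $S\subset I$ at level $u$ by
\[
\alpha_u(S)^2=R^{\eta-Gu}\sum_{i\in S}\|f_i\|_p^2 .
\]
A $u$-cluster $S$ has size $CR^{1-u}$ in $K$. Hence, for such $S$ and any partition of $S$,
\begin{equation}\label{eq:alpha}
\|f_S\|_p\lessapprox\alpha_u(S)\,R^{Du/p},\qquad
\sum_\tau\alpha_v(\tau)^2=R^{-G(v-u)}\alpha_u(S)^2 .
\end{equation}

\subsection{Sparseness}

Let $T^0$ be one of the comparable bodies $T_i^0$. All bodies whose sparseness we consider will lie in $CRT^0$. A measurable set $Y\subset X$ is \textbf{large} if $|Y|\gtrapprox1$. Put
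\[
\Theta_B(Y)=\sup_x\frac{|Y\cap(x+B)|}{|B|}.
\]
Then $|Y|\le\Theta_B(Y)\,|Y+B|$ and $\one_Y*\phi_B\lesssim\Theta_B(Y)$. By \eqref{eq:const} and Plancherel's theorem,
\begin{equation}\label{eq:sample}
\int_{Y+z}|g|^r\lesssim\Theta_B(Y)\,\|g\|_r^r,\qquad
\int_{B^\circ}|\widehat{\one_Y}|^2\lesssim\Theta_B(Y),
\end{equation}
for all $z$ and all $g$ with spectrum in a translate of $CB^\circ$.

We say that a large set $Y$ has \textbf{sparseness} $s(B)$ with respect to $B$ if
\[
\Theta_B(Y)\lessapprox R^{-s(B)}\qquad\text{and}\qquad|Y+B|\lessapprox R^{s(B)}.
\]
This number is unique and nonnegative, and every large subset of $Y$ has the same sparseness. If $B\subset CB'$, then $s(B)\le s(B')$.

\begin{lem}\label{lem:submod}
For given $B$, every large set has a large subset for which $s(B)$ is defined. If all four terms are defined, then
\[
s(B+B')+s(B\cap B')\le s(B)+s(B').
\]
\end{lem}

\begin{proof}
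By \eqref{eq:const}, we have $|f_I|^p*\phi_{T^0}\gtrapprox1$ on $X+T^0$. Thus $|X+T^0|\lessapprox1$, and $|X+B|\lessapprox R^d$. Tile $\R^d$ by translates of a box comparable to $B$. The cells in which $Y$ has density below $R^{-d-1}$ contain less than half of $Y$. Sort the other cells by the dyadic size of the density, and keep the class containing the largest part of $Y$. This proves the first claim.

For the second, choose coordinates in which $B$ and $B'$ are comparable to axis-parallel boxes with dyadic side lengths. Use the corresponding dyadic tilings for all four bodies. For a cell $Z$ of type $B+B'$, let $n_Z$ and $n_Z'$ be the numbers of cells of types $B$ and $B'$ in $Z$ that meet $Y$. At most $n_Zn_Z'$ cells of type $B\cap B'$ in $Z$ meet $Y$. Therefore
\[
|Y\cap Z|\lessapprox n_Zn_Z'\,|B\cap B'|\,R^{-s(B\cap B')},\qquad
|Y\cap Z|\lessapprox|B+B'|\,R^{-s(B+B')}.
\]
Moreover $\sum n_Z\lessapprox R^{s(B)}/|B|$, $\sum n'_Z\lessapprox R^{s(B')}/|B'|$, and $|B+B'|\,|B\cap B'|\lesssim|B|\,|B'|$. Take the geometric mean of the two displayed bounds and sum over $Z$ by the Cauchy--Schwarz inequality. This gives $1\lessapprox|Y|^2\lessapprox R^{s(B)+s(B')-s(B+B')-s(B\cap B')}$.
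\end{proof}

Whenever we write $s(B)$, it is understood that the current set $Y$ has been replaced by a large subset for which this number is defined. Later replacements of this kind do not change its value.

\subsection{Extremal pairs}

\begin{defn}
An \textbf{extremal pair} of level $u<1$ consists of a nonempty $u$-cluster $S$ and a large set $Y$ such that
\begin{enumerate}
\item $|f_S|\gtrapprox\alpha_u(S)$ on some translate of $Y$;
\item $\Theta_{T_i^u}(Y)\lessapprox R^{-Du}$ for $i\in S$.
\end{enumerate}
A \textbf{refinement} of $(S,Y)$ is an extremal pair $(S',Y')$ of the same level with $S'\subset S$ and $Y'\subset Y$.
\end{defn}

By Lemma~\ref{lem:start}, $(I,X)$ is an extremal pair of level $0$. Replacing $Y$ by a large subset gives a refinement. If $S$ is partitioned into $R^{o(1)}$ classes, then by the triangle inequality one class, together with a large subset of $Y$, is a refinement. We call this operation \textbf{sorting}. For an extremal pair, \eqref{eq:alpha} and \eqref{eq:sample} give $\Theta_{T_i^u}(Y)\gtrapprox R^{-Du}$. Consequently,
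\begin{equation}\label{eq:sT}
s(T_i^u)=Du\qquad(i\in S).
\end{equation}

In the next three lemmas, $(S,Y)$ is an extremal pair of level $u$, and $v=u+\gamma<1$ with $\gamma>0$. We fix any $v$-partition of $S$, and let $\Pi_\tau$ be the multipliers of the Whitney family $(\Gamma_\tau)$ in $K_v$. After translating all functions, we may assume that (1) holds on $Y$ itself.

The first lemma uses the differentiability of $\eta$ to show that only one amplitude of each $f_\tau$ matters.

\begin{lem}\label{lem:amp}
There are sets $E_\tau$ with $|E_\tau|\lessapprox R^{Dv}$ on which $\alpha_v(\tau)\lessapprox|f_\tau|\lessapprox\alpha_v(\tau)$, such that the functions $g_\tau=\Pi_\tau(f_\tau\one_{E_\tau})$ and $g=\sum_\tau g_\tau$ satisfy
\[
\int_Y|g|^2\gtrapprox\alpha_u(S)^2,\qquad
\|g_\tau\|_q\lessapprox\alpha_v(\tau)\,R^{Dv/q}\quad(2\le q\le\infty).
\]
In particular, the partition has $\gtrapprox R^{G\gamma}$ members.
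\end{lem}

\begin{proof}
Fix $\eps>0$, and let $E_\tau$ be the set where $R^{-\eps}\le|f_\tau|/\alpha_v(\tau)\le R^\eps$. Let $h_\tau$ be the part of $f_\tau$ above this range, and let $2<r<p$. By \eqref{eq:alpha},
\[
\|h_\tau\|_r^r\lessapprox R^{-\eps|r-p|}\,\alpha_v(\tau)^r\,R^{Dv}.
\]
The same holds for the part below this range if $r>p$. In either case, we use \eqref{eq:sample} with $B=T_i^u$, the definition of $\eta(1-2/r)$, and \eqref{eq:alpha}. This gives
\[
\Bigl\|\sum_\tau\Pi_\tau h_\tau\Bigr\|_{L^r(Y)}^2\lessapprox R^{a}\,\alpha_u(S)^2,\qquad
a=\gamma\Bigl(\eta\bigl(1-\tfrac2r\bigr)+\frac{2D}r-G\Bigr)-\frac{2\eps|r-p|}r .
\]
Since $\eta'(\sigma)=D$, the expression in large parentheses is $o(|r-p|)$ as $r\to p$. So $a<0$ for $r$ close to $p$. As $|Y|\le1$, it follows that $\|g\|_{L^2(Y)}\ge\frac12\|f_S\|_{L^2(Y)}$ for large $R$. We may now take $\eps=o(1)$. The bound for $|E_\tau|$ follows from \eqref{eq:alpha}, and it implies the bounds for $g_\tau$.

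If the partition has $N$ members, then $\alpha_u(S)^2\lessapprox N\sum_\tau\|g_\tau\|_\infty^2\lessapprox NR^{-G\gamma}\alpha_u(S)^2$.
\end{proof}

Next we show that a single smaller cluster is extremal on a large part of $Y$.

\begin{lem}\label{lem:descent}
There are a member $\tau$ of the partition and a set $Y'\subset Y$ such that $(\tau,Y')$ is an extremal pair of level $v$.
\end{lem}

\begin{proof}
Let $T=T_i^u$ with $i\in S$, and put $\rho=\one_Y*\phi_{T,2d+2}$. Then $\rho\lessapprox R^{-Du}$. By Lemma~\ref{lem:amp}, \eqref{eq:const}, Proposition~\ref{prop:weighted} and \eqref{eq:peetre},
\[
\alpha_u(S)^2\lessapprox R^{-(1-\sigma)Du}\int|g|^2\rho^\sigma
\lessapprox R^{-(1-\sigma)Du+\eta\gamma}\sum_\tau\alpha_v(\tau)^2\int_{E_\tau}(\one_Y*\phi_{T_\tau})^\sigma .
\]
Recall that $G-\eta=(1-\sigma)D$. By \eqref{eq:alpha}, there is thus a $\tau$ for which $F=R^{Dv}\,\one_Y*\phi_{T_\tau}$ satisfies $\int_{E_\tau}F^\sigma\gtrapprox R^{Dv}$.

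Since $\int F\lesssim R^{Dv}$, the set where $F>R^\eps$ contributes $O(R^{Dv-\eps(1-\sigma)})$ to this integral. So there is $E'\subset E_\tau$ with $F\lessapprox1$ on $E'$ and $\int_{E'}F^\sigma\gtrapprox R^{Dv}$. By H\"older's inequality and the bound for $|E_\tau|$, we get $\int_{E'}F\gtrapprox R^{Dv}$. In other words,
\[
\int\phi_{T_\tau}(z)\,|(Y+z)\cap E'|\,dz\gtrapprox1 .
\]
The region $|z|_{T_\tau}>R^\eps$ contributes $O(R^{-\eps})$. Hence $Y'=Y\cap(E'-z)$ is large for some $z$ with $|z|_{T_\tau}\lessapprox1$. On $Y'+z$ we have $|f_\tau|\gtrapprox\alpha_v(\tau)$. For $y\in Y'$,
\[
|Y\cap(y+2T_\tau)|\lessapprox|T_\tau|\,R^{-Dv}F(y+z)\lessapprox|T_\tau|\,R^{-Dv}.
\]
This shows that $\Theta_{T_\tau}(Y')\lessapprox R^{-Dv}$.
\end{proof}

The induction hypothesis enters only through the next lemma. It says that $Y$ is sparse along any subspace on which the bodies $T_i^v$ nearly agree.

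\begin{lem}\label{lem:key}
There is a constant $C_0=C_0(d,D,G)$ with the following property. Let $V\subset\R^d$ be a subspace of dimension $k\ge1$, let $W$ be a body in $V$, and let $\theta\ge0$. Suppose that
\[
W\subset T_i^v\cap V\subset R^{\theta+o(1)}W\qquad\text{for all }i\in S.
\]
Then, for $i\in S$,
\[
s(T_i^u+W)\ge Du+\Bigl(\beta+\frac k2\Delta\Bigr)\gamma-C_0\theta .
\]
\end{lem}

\begin{proof}
If $k=d$, Lemma~\ref{lem:shape} in $K_v$ shows that the partition has $\lessapprox R^{C\theta}$ members. Thus $G\gamma\le C\theta$ by Lemma~\ref{lem:amp}. For large $C_0$, the claim then follows from \eqref{eq:sT}.

Let $k<d$, $T=T_i^u$ and $U=T+W$. Identify $V$ with $\R^k$ so that $W$ is comparable to $\BB$. Let $\pi:\R^d\to\R^k$ be the restriction of frequencies, viewed as linear functionals, to $V$. Since $\pi M_\tau$ is the polar of $T_\tau\cap V$,
\[
R^{-\theta-o(1)}\BB\subset\pi M_\tau\subset C\BB .
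\]
For $n\in\Z^k$, let $g^{(n)}$ be the sum of the functions $g_\tau$ from Lemma~\ref{lem:amp} with $\pi\xi_{i(\tau)}\in n+[0,1)^k$. The image under $\pi$ of the spectrum of $g^{(n)}$ lies in $n+C\BB$.

Let $\psi\ge0$ be a Schwartz function of integral $1$, adapted to $U$, with spectrum in $U^\circ$. Put $F=\one_{Y+U}*\phi_U*\psi$. Then
\[
\one_Y*\phi_{T,2d+2}(x)\lesssim\Theta_T(Y)\sup_{y\in Y}(1+|x-y|_U)^{-d-1}\lessapprox R^{-Du}F(x).
\]
Since $\pi U^\circ\subset C\BB$, we have $\int g^{(n)}\overline{g^{(n')}}F=0$ unless $|n-n'|\lesssim1$.

Put $q=p_{d-k}$ and $m=(d-k+1)/2$, so that $1/m+2/q=1$. We use \eqref{eq:const}, this orthogonality, and H\"older's inequality. We then apply Proposition~\ref{prop:slab} to each $g^{(n)}$, with $\pi$ rescaled and $\Lambda\lessapprox R^\theta$. The result is
\begin{align*}
\alpha_u(S)^2&\lessapprox R^{-Du}\sum_n\int|g^{(n)}|^2F
\le R^{-Du}\,\|F\|_m\sum_n\|g^{(n)}\|_q^2\\
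&\lessapprox R^{-Du+s(U)/m+2k\theta}\sum_\tau\|g_\tau\|_q^2
\lessapprox R^{-Du+s(U)/m+2k\theta+Dv(1-1/m)-G\gamma}\,\alpha_u(S)^2 .
\end{align*}
The last exponent equals $\Delta\gamma+(s(U)-Dv)/m+2k\theta$, and it must be nonnegative. Since $D-m\Delta=\beta+\frac k2\Delta$, the claim follows.
\end{proof}

\section{Proof of the decoupling theorem}\label{sec:proof}

We keep the assumptions of Section~\ref{sec:extremal} and derive a contradiction in two stages.

\subsection{Sparseness in a common body}

For $S\subset I$, put $B^v(S)=\bigcap_{i\in S}T_i^v$. We show that $s(B^v(S))$ grows with $v$ at a rate of essentially
\[
b:=\beta+\frac d2\Delta=D-\frac\Delta2
\]
or more. Each $T_i^v$ is about as thin as $B^v(S)$ in some directions, and Lemma~\ref{lem:key} applies to those directions. We choose several indices whose thin directions together span $\R^d$, and add the resulting estimates by Lemma~\ref{lem:submod}. The idea of using one cap to gain orthogonality in another appears in the bilinear proofs of decoupling for curves \cite{Li,GLYZ}.

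\begin{lem}\label{lem:step}
Let $h>0$, let $\Lambda\ge d$ be an integer, and put $\gamma_l=\Lambda^lh$ and $L=d^2+1$. Let $\gamma_L<v<1$. Every extremal pair $(S,Y)$ of level $0$ has a refinement $(S',Y')$ such that, for some $l\in\{1,\dots,L\}$,
\[
s\bigl(B^v(S')\bigr)\ge s\bigl(B^{v-\gamma_l}(S)\bigr)+\Bigl(b-\frac{d^2C_0}\Lambda\Bigr)\gamma_l .
\]
\end{lem}

\begin{proof}
We write $Y$ for the current large set, which shrinks finitely many times.

\smallskip
\textbf{Step 1}: We stabilize the common body. If some refinement, along some subsequence, multiplies $|B^v(S)|$ by at least $R^{h/2}$, pass to it. This can happen only $O(1/h)$ times, since $cT^0\subset B^v(S)\subset CRT^0$. We arrive at a pair $(S',Y)$. Put $B=B^v(S')$. By \eqref{eq:vol}, every further refinement $(S'',Y'')$ satisfies
\begin{equation}\label{eq:stable}
B^v(S'')\subset CR^{h/2}B .
\end{equation}
Choose a Euclidean structure whose unit ball is comparable to $B$. For $i\in S'$, let $H_i$ be a quadratic form comparable to $|\cdot|_{T_i^v}^2$. Its eigenvalues lie between $cR^{-2}$ and $C$.

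\smallskip
\textbf{Step 2}: We choose indices $i_1,\dots,i_d\in S'$. Suppose that $i_1,\dots,i_{j-1}$ have been chosen, and put
\[
A_{j-1}=H_{i_1}+\dots+H_{i_{j-1}},\qquad A_0=0.
\]
Fix an orthonormal eigenbasis of $A_{j-1}$, ordered by decreasing eigenvalues. We call it the $j$-th basis. Sort $S'$ by the dyadic sizes of all principal minors of $H_i$ in this basis. This gives a refinement $(S_j,Y)$ on which each of these minors is constant up to a factor $2$. By \eqref{eq:stable}, all diagonal entries of $H_i$ are $\gtrsim R^{-h}$ for $i\in S_j$.

Starting from $(S_j,Y)$, apply Lemma~\ref{lem:descent} successively at the levels $v-\gamma_L<\dots<v-\gamma_1$. We obtain sets $S_j\supset\tau_{j,L}\supset\dots\supset\tau_{j,1}$ such that $(\tau_{j,l},Y)$ is an extremal pair of level $v-\gamma_l$. Choose $i_j\in\tau_{j,1}$. All these pairs, and $(S',Y)$, remain extremal when $Y$ shrinks later.

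\smallskip
\textbf{Step 3}: We choose the scale and the subspaces. For $1\le j\le d$, write the eigenvalues of $A_j$ as $R^{-2t_{j,r}+o(1)}$, where $0\le t_{j,1}\le\dots\le t_{j,d}$. There is $l\in\{1,\dots,L\}$ such that none of these $d^2$ numbers lies in $(\gamma_{l-1},\gamma_l]$. Put $\theta=\gamma_{l-1}$ and $\gamma=\gamma_l$. Then $h\le\theta$, and
\begin{equation}\label{eq:gap}
t_{j,r}\le d\theta\ \Longrightarrow\ t_{j,r}\le\theta,\qquad\qquad
t_{j,r}>\theta\ \Longrightarrow\ t_{j,r}>\gamma .
\end{equation}
Let $n_j$ be the number of $r$ with $t_{j,r}\le\theta$, and put $n_0=0$.

Suppose that $n_{j-1}<d$. In the $j$-th basis, $A_{j-1}$ is diagonal. The principal minors of $A_j$ therefore have the expansion
\begin{equation}\label{eq:minors}
\det(A_j)_J=\sum_{J=J'\sqcup J''}\det(H_{i_j})_{J'}\,\det(A_{j-1})_{J''},
\end{equation}
in which all factors are nonnegative and bounded. Recall also that the product of the $n$ largest eigenvalues of $A_j$ is comparable to its largest principal minor of order $n$.

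Take $J=\{1,\dots,n_{j-1}+1\}$ and $J'=\{n_{j-1}+1\}$. By Step 2, this term of \eqref{eq:minors} is $\gtrapprox R^{-2d\theta}$. Thus $t_{j,n_{j-1}+1}\le d\theta$, and \eqref{eq:gap} shows that $k_j:=n_j-n_{j-1}\ge1$. It follows that there is a first index $j_0\le d$ with $n_{j_0}=d$, and that $k_1+\dots+k_{j_0}=d$.

Let $j\le j_0$. Some principal minor of $A_j$ of order $n_j$ is $\gtrapprox R^{-2d\theta}$, and so is one term of its expansion \eqref{eq:minors}. For this term, \eqref{eq:gap} forces $J''\subset\{1,\dots,n_{j-1}\}$. Hence $J'$ contains $k_j$ indices greater than $n_{j-1}$. Let $V_j$ be the span of the corresponding basis vectors, and put $W_j=B\cap V_j$. By Fischer's inequality, the determinant of $H_{i_j}|_{V_j}$ is $\gtrapprox R^{-2d\theta}$. By Step 2, the same holds for every $H_i$ with $i\in S_j$. Therefore
\begin{equation}\label{eq:tight}
W_j\subset T_i^v\cap V_j\subset R^{d\theta+o(1)}W_j\qquad(i\in S_j).
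\end{equation}
On the other hand, \eqref{eq:gap} gives $A_{j-1}\lesssim R^{-2\gamma}$ on $W_j$. With $u=v-\gamma$, Lemma~\ref{lem:scales} then yields
\begin{equation}\label{eq:long}
W_j\subset C\,T_{i_r}^u\qquad(r<j).
\end{equation}

\smallskip
\textbf{Step 4}: Put $U_0=B$ and $U_j=U_{j-1}\cap T_{i_j}^u$. By \eqref{eq:long}, $W_j\subset CU_{j-1}$. We use Lemma~\ref{lem:submod}, and then apply \eqref{eq:sT} and Lemma~\ref{lem:key} to the pair $(\tau_{j,l},Y)$, which is permitted by \eqref{eq:tight}. This gives
\[
s(U_{j-1})-s(U_j)\ge s(T_{i_j}^u+W_j)-s(T_{i_j}^u)
\ge\Bigl(\beta+\frac{k_j}2\Delta\Bigr)\gamma-C_0d\theta .
\]
Sum over $j\le j_0$. Since $\beta>0$ and $\theta=\gamma/\Lambda$, we get $s(B)-s(U_{j_0})\ge(b-d^2C_0/\Lambda)\gamma$. Finally, $U_{j_0}\supset B^u(S)$.
\end{proof}

\begin{cor}\label{cor:common}
For each $\eps>0$, there is an extremal pair $(S,Y)$ of level $0$ with $s(B^{1/2}(S))\ge b/2-\eps$.
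\end{cor}

\begin{proof}
Choose $\Lambda$ so large that $b'=b-d^2C_0/\Lambda>0$, and let $1/(2h)$ be an integer. For $v=h,2h,\dots,1/2$, we construct successive refinements $(S_v,Y_v)$ of $(I,X)$ with
\[
s(B^v(S_v))\ge b'(v-\gamma_L).
\]
For $v\le\gamma_L$, this holds because $s\ge0$. For $v>\gamma_L$, apply Lemma~\ref{lem:step} to $(S_{v-h},Y_{v-h})$, and note that $B^{v-\gamma_l}(S_{v-h})\supset B^{v-\gamma_l}(S_{v-\gamma_l})$. It remains to take $\Lambda$ large and then $h$ small.
\end{proof}

\subsection{Counting the clusters}

We now bound the number of clusters from above. The Fourier transform of $\one_Y$ must have substantial mass on each centered body $M_\tau$, even after a neighborhood of any hyperplane is removed. But $d-1$ independent frequencies in $M_\tau$ nearly determine $\tau$. For $d=2$, this is close to the high/low method of \cite{GMW,Roy}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
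Let $u=1/2$ and $0<\gamma<1/2$. Take the pair $(S,Y)$ from Corollary~\ref{cor:common} with $\eps=\gamma$, and put $B=B^u(S)$. Sort $S$ by the dyadic size of the $M_i^u$-gauge of a fixed nonzero vector. After rescaling that vector, we have some $\omega_0$ with
\[
\tfrac12\le|\omega_0|_{M_i^u}\le1\qquad(i\in S).
\]
Fix a $u$-partition of $S$, and let $\nu$ be the measure with density $|\widehat{\one_Y}|^2$. Every $M_\tau$ lies in $B^\circ$, and \eqref{eq:sample} gives
\begin{equation}\label{eq:total}
\nu(B^\circ)\lessapprox R^{-bu+\gamma}.
\end{equation}
Call $\tau$ \textbf{good} if, for every $z$ with $|z|_{T_\tau}=1$,
\begin{equation}\label{eq:good}
\nu\bigl(\{\omega\in M_\tau:|\langle z,\omega\rangle|\ge R^{-\gamma}\}\bigr)\ge R^{-Du-\gamma}.
\end{equation}

\smallskip
\textbf{Step 1}: There are $\gtrapprox R^{Gu}$ good clusters. By sorting, either the union of the good clusters or the union of the others gives a refinement. In the first case, the claim follows from Lemma~\ref{lem:amp}. We show that the second case is impossible.

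In that case, Lemma~\ref{lem:descent} gives an extremal pair $(\tau,Y')$ of level $u$ with $Y'\subset Y$, for which \eqref{eq:good} fails for some $z$. Put $T=T_\tau$ and $U=T+R^\gamma[-z,z]$. Sort $\tau$ by the dyadic lengths of the segments $T_i^{u+\gamma}\cap\R z$, all of which lie in $CR^\gamma[-z,z]$. Apply Lemma~\ref{lem:key} to the shortest segment of the selected class, with $k=1$ and $\theta=0$. After shrinking $Y'$, we have for this set
\[
s(T)=Du,\qquad s(U)\ge Du+\beta\gamma .
\]

Let $\psi>0$ be a Schwartz function of integral $1$, adapted to $T$, with spectrum in $M_\tau$ and $\psi\gtrsim|T|^{-1}$ on $T$. Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define $\psi'$ by
\[
\widehat{\psi'}(\omega)=\widehat\psi(\omega)\,\chi(R^\gamma\langle z,\omega\rangle).
\]
This is a bump function adapted to $CU^\circ$, so $|\psi'|\lesssim\phi_U$. By the Cauchy--Schwarz inequality,
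\[
\int_Y\one_{Y'}*\psi\gtrsim\bigl\|\one_{Y'}*|T|^{-1}\one_{T/2}\bigr\|_2^2\gtrsim\frac{|Y'|^2}{|Y'+T|}\gtrapprox R^{-Du},
\]
whereas $|\int_Y\one_{Y'}*\psi'|\lesssim\Theta_U(Y')\lessapprox R^{-Du-\beta\gamma}$. The Fourier transform of $\psi-\psi'$ is bounded and supported in the set in \eqref{eq:good}. By Plancherel's theorem, the failure of \eqref{eq:good}, and \eqref{eq:sample},
\[
R^{-Du}\lessapprox\Bigl|\int_Y\one_{Y'}*(\psi-\psi')\Bigr|
\lesssim R^{-(Du+\gamma)/2}\Bigl(\int_{M_\tau}|\widehat{\one_{Y'}}|^2\Bigr)^{1/2}
\lessapprox R^{-Du-\gamma/2}.
\]
This is a contradiction.

\smallskip
\textbf{Step 2}: We bound the number $N$ of good clusters from above. For good $\tau$, let $\Omega_\tau$ be the set of $(\omega_1,\dots,\omega_{d-1})\in M_\tau^{d-1}$ such that each $\omega_j$ has distance at least $R^{-\gamma}$ from the span of $\omega_0,\dots,\omega_{j-1}$, in the gauge of $M_\tau$. Given $\omega_0,\dots,\omega_{j-1}$, we can apply \eqref{eq:good} with a vector $z$ that annihilates them. By Fubini's theorem,
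\[
\nu^{\otimes(d-1)}(\Omega_\tau)\ge R^{-(d-1)(Du+\gamma)}.
\]
For a tuple in $\Omega_\tau$, the body $Z=\conv(\pm\omega_0,\dots,\pm\omega_{d-1})$ lies in $M_\tau$ and has volume $\gtrsim R^{-d\gamma}|M_\tau|$. By \eqref{eq:vol}, $Z\subset M_\tau\subset CR^{d\gamma}Z$. Lemma~\ref{lem:shape} in $K_u$ shows that a given tuple belongs to $O(R^{C\gamma})$ of the sets $\Omega_\tau$. Together with \eqref{eq:total}, this yields
\[
N\lessapprox R^{(d-1)(D-b)u+C\gamma}=R^{(d-1)\Delta u/2+C\gamma},
\]
where $C$ depends only on $d$.

\smallskip
\textbf{Step 3}: Compare the two steps and let $\gamma\to0$. We obtain $G\le\frac{d-1}2\Delta$, contrary to \eqref{eq:beta}. This completes the induction and proves the first assertion of the theorem.

Finally, let $K$ be a cone, and let $\pi$ be a linear functional that is positive on $K$. Then $\pi M_K(\xi)=[-\pi\xi,\pi\xi]$, so $\log\pi$ is $1$-Lipschitz by Lemma~\ref{lem:metric}(2). A Whitney family of size $R$ therefore splits into $O(\log R)$ subfamilies on each of which $\pi$ is constant up to a bounded factor. Proposition~\ref{prop:slab} with $k=1$ applies to each of them, and gives the inequality for $p=p_{d-1}$. Smaller exponents follow by interpolation, as in Lemma~\ref{lem:eta}.
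\end{proof}

\section{Applications}\label{sec:appl}

We now deduce the other two results of the introduction. From here on, $p$ is again a general exponent.

\subsection{Embeddings of decomposition spaces}

Every convex domain has a covering of the kind required in Theorem~\ref{thm:emb}. Indeed, take a maximal $c$-separated set $(\xi_i)$ with $c=c(d)$ small, and let $Q_i$ be the interior of $\xi_i+\frac12E_i$, where $E_i\subset M_K(\xi_i)$ is the John ellipsoid. By Lemma~\ref{lem:metric}, the interiors of the sets $\xi_i+\frac14E_i$ still cover $K$, intersecting ellipsoids are comparable, and each has boundedly many neighbors.

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Let $2\le p\le p_*$, and let $g_i\in L^p$ have spectrum in $\overline{Q_i}$. For fixed $j$, the indices with $e^n\le R_{ij}<e^{n+1}$ form a family of size $Ce^{2n}$. Apply Theorem~\ref{thm:main} to each of these families, with $\eps/4$ in place of $\eps$, and sum over $n\ge0$. This gives, uniformly in $j$,
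\begin{equation}\label{eq:global}
\Bigl\|\sum_{i\in I_j}g_i\Bigr\|_p\lesssim\Bigl(\sum_{i\in I_j}R_{ij}^{\,2\eps}\|g_i\|_p^2\Bigr)^{1/2}.
\end{equation}
The series converges unconditionally in $L^p$ if the right side is finite. Let $(\varphi_i)$ and $(\psi_j)$ be the partitions of unity for $\cQ$ and $\cP$. Their inverse Fourier transforms are bounded in $L^1$.

Ad (1): Let $f\in\cD(\cQ,L^p,\ell_w^{q_1})$ and $f_i=\cF^{-1}(\varphi_i\widehat f\,)$. Let $c_j$ be the $\ell^{q_1}(I_j)$ norm of $(w_i\|f_i\|_p)$. Each $i$ lies in boundedly many $I_j$, so $\|c\|_{\ell^{q_1}}\lesssim\|f\|$. By \eqref{eq:global} and H\"older's inequality,
\[
\Bigl\|\sum_{i\in I_j}f_i\Bigr\|_p\lesssim\bigl\|(R_{ij}^{\,\eps}/w_i)_{i\in I_j}\bigr\|_{\ell^r}\,c_j .
\]
Since $\psi_j\varphi_i=0$ for $i\notin I_j$, the series $\sum_i\varphi_i\widehat f$ converges to a distribution $g$ on the set covered by $\cP$, and $\|\cF^{-1}(\psi_jg)\|_p$ obeys the same bound. H\"older's inequality in $j$ gives the claim.

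Ad (2): The dual of \eqref{eq:global}, applied with the exponent $p'$, reads
\[
\Bigl(\sum_{i\in I_j}R_{ij}^{-2\eps}\,\|\cF^{-1}(\varphi_i\widehat g\,)\|_p^2\Bigr)^{1/2}\lesssim\|g\|_p .
\]
Let $f\in\cD(\cP,L^p,\ell_{\widetilde w}^{q_1})$. Let $\Psi_j$ be the sum of the $\psi_l$ over the neighbors of $j$ of a fixed, sufficiently high order. By almost subordinateness, $\Psi_j=1$ on $Q_i$ for $i\in I_j$. Put $g_j=\cF^{-1}(\Psi_j\widehat f\,)$. Since $\widetilde w$ is moderate, $\|(\widetilde w_j\|g_j\|_p)\|_{\ell^{q_1}}\lesssim\|f\|$. The dual estimate and H\"older's inequality give
\[
\bigl\|(w_i\|\cF^{-1}(\varphi_i\widehat f\,)\|_p)_{i\in I_j}\bigr\|_{\ell^{q_2}}
\lesssim\bigl\|(R_{ij}^{\,\eps}w_i)_{i\in I_j}\bigr\|_{\ell^r}\,\|g_j\|_p .
\]
The sets $I_j$ cover $I$, so H\"older's inequality in $j$ finishes the proof.
\end{proof}

\begin{example}
Let $K$ be bounded, let $\cP$ be the dyadic covering of $\R^d$, and put $t_i=\dist(\xi_i,\partial K)$ and $w_i=t_i^{-\lambda}$. Only finitely many $I_j$ are nonempty, and $R_{ij}\lesssim1/t_i$ for a fixed base point. Let $h$ be the infimum of all $a$ with $\sum_it_i^a<\infty$. For $2\le p\le p_d$ and $q\ge2$, the space $\cD(\cQ,L^p,\ell_w^q)$ embeds into $L^p$ if
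\[
\lambda>h\Bigl(\frac12-\frac1q\Bigr),
\]
and it does not if $\lambda<h(\frac12-\frac1q)$. This determines the critical exponent for every bounded convex domain. The sufficient condition in \cite[Theorem 7.4(1)]{V} requires $\lambda\ge h(\frac1{p'}-\frac1q)$.
\end{example}

\subsection{Lattice points in convex position}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
A lattice point outside $\conv\Xi$ has distance at least $cN^{-d}$ from it. Indeed, this distance equals the distance to the affine hull of some face, which is, up to a constant, a ratio of volumes of lattice simplices. Let $K$ be the open $r$-neighborhood of $\conv\Xi$, where $r=\frac c2N^{-d}$.

For distinct $\xi,\zeta\in\Xi$, the lattice point $2\xi-\zeta$ lies outside $\conv\Xi$, because $\xi$ is a vertex. So it lies outside $\Kb$, and Lemma~\ref{lem:metric}(1) gives $\delta_K(\xi,\zeta)>\log2$. The balls $\xi+\frac r2\BB$ thus form a Whitney family with bounded constant and size $CN^{d+1}$. Fix a nonzero Schwartz function $\psi$ with spectrum in $\frac12\BB$. Apply Theorem~\ref{thm:main} to the functions $a_\xi e^{2\pi i\langle x,\xi\rangle}\psi(rx)$, and use the periodicity of the exponential sum.
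\end{proof}

\section*{Concluding remarks}

Convexity alone suffices for $\ell^2$ decoupling up to the critical exponent of the sphere. In this range, embeddings of the associated decomposition spaces are therefore decided, up to an arbitrarily small power loss, by a condition on sequences. We have not treated the borderline weights for which the conditions of Theorem~\ref{thm:emb} hold only with $\eps=0$, nor embeddings with two different integrability exponents. For $p>p_d$ the best exponent depends on the domain, as the comparison of a ball with a cone shows. It would be interesting to describe it in terms of the Macbeath regions.

\end{document}
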